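\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathrm N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Leopoldt's conjecture for almost all quadratic extensions]{On Leopoldt's conjecture at the prime $2$ for almost all quadratic extensions of a number field}
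\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an arbitrary number field. We show that for $100\%$ of the quadratic extensions $K/F$, ordered by discriminant, the $2$-adic Leopoldt defect of $K$ equals that of $F$. Thus Leopoldt's conjecture at $2$ passes from $F$ to almost all of its quadratic extensions. We prove the same for the Gross--Kuz'min conjecture, and for Schneider's conjecture at each Tate twist. The proof is unconditional and uses no transcendence theory. It rests on a bound for the average number of Galois cocycles modulo $2^k$ in a family of quadratic twists.

As a consequence, almost all dihedral quartic fields, and in particular almost all totally real ones, satisfy the conjectures of Leopoldt and of Gross--Kuz'min at $2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field and $p$ a prime. Leopoldt's conjecture \cite{Le} asserts that units of $K$ which are independent over $\Z$ stay independent over $\Z_p$ in the product of the completions above $p$. We study the following question: if the conjecture holds for a field $F$, for how many extensions of $F$ can it be proved?

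Already for a totally real quadratic extension of a real quadratic field, the conjecture asks for the non-vanishing of a $2\times2$ determinant of $p$-adic logarithms, which transcendence theory cannot prove in general. Our setting is this: $p=2$, the field $F$ is fixed but arbitrary, and $K$ runs through the quadratic extensions of $F$. A property holds for \emph{almost all} $K$ if the proportion of exceptions among the $K$ with $|\mathrm{disc}\,K|\le X$ tends to $0$ as $X\to\infty$.

We treat three conjectures together. Let $G_{K,2}$ be the Galois group of the maximal extension of $K$ unramified outside $2$ and $\infty$. For an integer $n\ne1$ put
\[
\delta_n(K)=\dim_{\Q_2}H^2(G_{K,2},\Q_2(n)).
\]
Then $\delta_0(K)$ is the Leopoldt defect of $K$ at $2$ \cite[\S10.3]{NSW}. Schneider \cite{Sc} conjectured that $\delta_n(K)=0$ for all $n\neq1$. This is known for $n\ge2$, by work going back to Soul\'e \cite{So}, and is open for $n\le0$.

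Let $\kappa$ be the $2$-adic cyclotomic character. Define $\delta_1(K)+1$ to be the dimension of the space of continuous homomorphisms $G_K\to\Q_2$ whose restriction at every finite place is a multiple of $\log\kappa$. The Gross--Kuz'min conjecture \cite{Gro,Ku}, in Jaulent's formulation \cite{Ja}, states that $\delta_1(K)=0$.

\begin{theorem}\label{main}
Let $F$ be a number field and $n$ an integer. Then $\delta_n(K)=\delta_n(F)$ for almost all quadratic extensions $K/F$. In particular, if $F$ satisfies Leopoldt's conjecture (resp.\ the Gross--Kuz'min conjecture) at $2$, then so do almost all of its quadratic extensions.
\end{theorem}

Earlier results are mainly of two kinds. Transcendence methods prove Leopoldt's conjecture for abelian extensions of $\Q$ and of imaginary quadratic fields \cite{Ax,Br}, and the Gross--Kuz'min conjecture for abelian fields \cite{Gre}. They also bound the Leopoldt defect by half the unit rank \cite{Wa}, and settle some further Galois types \cite{EKW,Ma}. Algebraic methods give ascent in $p$-extensions with few tamely ramified primes \cite{Mi,MN}, and handle parametric families with explicit units \cite{BS,FJ}. For a general $F$, none of these reaches a positive proportion of the quadratic extensions.

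Theorem~\ref{main} will be deduced from a vanishing theorem for quadratic twists. For a $2$-adic representation $V$ of $G_F$, put
\[
\Sel(F,V)=\{c\in H^1(F,V):\ c_v\in H^0(F_v,V)\cup\log\kappa\ \text{ for every finite place }v\}.
\]
Here $\cup$ is the cup product. Where $H^0(F_v,V)=0$, the condition is simply $c_v=0$.

\begin{theorem}\label{vanish}
Let $F$ be a number field and $m$ an integer. Then $\Sel(F,\Q_2(m)\otimes\chi)=0$ for almost all quadratic characters $\chi$ of $G_F$.
\end{theorem}

The proof compares two rates of growth. If the group is non-zero, then for every $k$ there are at least $4^k/2$ cocycles modulo $2^k$ that satisfy the local conditions and are non-trivial in a suitable sense. We show that the average number of such cocycles is at most $2^{k+1}+o(1)$. The obstruction to lifting a cocycle from $2^k$ to $2^{k+1}$ is tested against elements of $F^\times$ modulo squares. At most four of these elements are estimated trivially, and the others give sums with cancellation (Theorem~\ref{cancel}).

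The closest earlier work is that of Smith \cite{Sm1,Sm2} on $2^\infty$-class groups and Selmer groups in twist families; see also \cite{KP}, and \cite{PS} for $4$-ranks of ray class groups. The idea of varying the prime factors of the twist over a grid, and of taking iterated differences to isolate a Galois-theoretic symbol, is Smith's. His application to class groups assumes $\sqrt{-1}\notin F$. Under that assumption it may also be possible to extract Theorem~\ref{vanish} from his general theory. We do not use his theorems, and we need no assumption on $F$.

We use a first moment, in the spirit of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}, at every level $2^k$. Cocycles are described by their values on the generators of a free pro-$2$ group, as in \cite{Ko,Mo}. The Frobenius elements are lifted to this group at random, so that symbols which are not defined on the Galois group average to zero.

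\begin{corollary}\label{D4}
Order the quartic fields whose Galois closure is dihedral of order $8$ by absolute discriminant. Almost all of them satisfy the Leopoldt and Gross--Kuz'min conjectures at $2$. The same is true among the totally real ones.
\end{corollary}

\begin{proof}
Such a field has a unique quadratic subfield $F$, and $\delta_0(F)=\delta_1(F)=0$ by \cite{Br,Gre}. By \cite{CDO}, the number of these fields with absolute discriminant at most $X$ and with a given $F$ is asymptotic to $c_FX$. The total number is asymptotic to $(\sum_Fc_F)X$, and the sum converges. So finitely many $F$ account for all but an arbitrarily small proportion of the fields, and Theorem~\ref{main} applies to each of these $F$. The totally real fields form a positive proportion of the total.
\end{proof}

Our argument says nothing about odd $p$. It gives no rate of decay for the exceptional set, and it does not decide the conjectures for any given field.

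Section~\ref{S2} deduces Theorem~\ref{main} from Theorem~\ref{vanish}. Section~\ref{S3} turns the local conditions into linear equations. In Section~\ref{S4} we prove Theorem~\ref{vanish} modulo Theorem~\ref{cancel}, and in Section~\ref{S5} we prove Theorem~\ref{cancel}.

\section{Proof of Theorem~\ref{main} modulo Theorem~\ref{vanish}}\label{S2}

Put $m=1-n$. If $n=1$, then $\dim\Sel(K,\Q_2)=\delta_1(K)+1$ by definition.

Suppose $n\neq1$. Then $H^0(K_v,\Q_2(m))=0$ at every finite place $v$. Hence $H^2(K_v,\Q_2(n))=0$ by local duality, and for $v\nmid2$ the unramified subspace of $H^1(K_v,\Q_2(m))$ is zero. So $\Sel(K,\Q_2(m))$ is the group of classes in $H^1(G_{K,2},\Q_2(m))$ that are trivial at the places above $2$. By Poitou--Tate duality \cite[\S8.6]{NSW} it is dual to $H^2(G_{K,2},\Q_2(n))$, and so has dimension $\delta_n(K)$.

The same statements hold for $F$. Let $\chi$ be the character of $K/F$. Shapiro's lemma is compatible with localization and with cup product by $\log\kappa$, so
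\[
\Sel(K,\Q_2(m))\cong\Sel(F,\Q_2(m))\oplus\Sel(F,\Q_2(m)\otimes\chi).
\]
Therefore $\delta_n(K)-\delta_n(F)=\dim\Sel(F,\Q_2(m)\otimes\chi)$ for every $n$, and Theorem~\ref{vanish} implies Theorem~\ref{main}.

\section{Cocycles modulo powers of two}\label{S3}

From now on $F$ and $m$ are fixed. Fix a finite set $S$ of places, containing those above $2$ and $\infty$, such that $\Pic(\mathcal O_S)=0$. Put $s=\#S$, and let $\varepsilon_1,\dots,\varepsilon_s$ be a basis of $\mathcal O_S^\times$ modulo squares. For $\fp\notin S$ fix a generator $\pi_\fp$ of $\fp\mathcal O_S$. Implied constants may depend on these data.

For $x\in F^\times$ let $[x]\colon G_F\to\F_2$ be the Kummer character, and put $\chi_x=(-1)^{[x]}$. Every class of $F^\times$ modulo squares is uniquely of the form
\[
d=\varepsilon\prod_{\fp\mid\fd}\pi_\fp ,
\]
where $\varepsilon\in\mathcal O_S^\times/\mathcal O_S^{\times2}$ and $\fd$ is a squarefree ideal prime to $S$. We have $|\mathrm{disc}\,F(\sqrt d)|\asymp\N\fd$, and there are $\asymp X$ such ideals of norm at most $X$. So we fix $\varepsilon$, put $\psi_d=\kappa^m\chi_d$, and call $\fd$ \emph{exceptional} if $\Sel(F,\Q_2(\psi_d))\ne0$. We must show that $o(X)$ ideals of norm at most $X$ are exceptional. We write $\omega$ for the number of prime factors of $\fd$, and $S(\fd)$ for the union of $S$ with these primes.

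\subsection*{Markings}
Let $\Sigma$ consist of $S$ and all primes of norm at most $2X$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $F$ unramified outside $\Sigma$. For $v\in\Sigma$, let $G_v$ be the maximal pro-$2$ quotient of the absolute Galois group of $F_v$. There is a map $\iota_v\colon G_v\to G$, defined up to conjugation. Fix a minimal set of generators $\sigma_{v,i}$ of $G_v$. For $\fp\in\Sigma\setminus S$ there are two; we take $\sigma_{\fp,1}$ to generate inertia and $\sigma_{\fp,2}$ to be a Frobenius element.

The characters $[\varepsilon_i]$ and $[\pi_\fp]$ form a basis of $H^1(G,\F_2)$. Fix $g_1,\dots,g_s\in G$ with $[\varepsilon_i](g_l)=\delta_{il}$ and $[\pi_\fp](g_l)=0$. Let $\cF$ be the free pro-$2$ group on symbols $\gamma_1,\dots,\gamma_s$ and $\tau_\fp$ for $\fp\in\Sigma\setminus S$. For any choice of the $\iota_\fp$, the map
\[
\cF\to G,\qquad\gamma_l\mapsto g_l,\quad\tau_\fp\mapsto\iota_\fp(\sigma_{\fp,1}),
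\]
is an isomorphism on Frattini quotients, hence surjective.

A \emph{marking} is a choice of the $\iota_v$, together with lifts $y_{v,i}\in\cF$ of the elements $\iota_v(\sigma_{v,i})$, subject to $y_{\fp,1}=\tau_\fp$ for $\fp\notin S$. We write $y_\fp=y_{\fp,2}$. To choose a \emph{random marking}, we first conjugate fixed maps $\iota_v$ by independent Haar-random elements of $G$. We then choose the remaining lifts independently, each from the Haar measure on its fibre. Characters of $G$, viewed on $\cF$, do not depend on the marking. In the rest of this section the marking is arbitrary and $1<\N\fd\le2X$.

\subsection*{The equations}
Write $\psi=\psi_d$. A continuous cocycle $c\colon\cF\to\Z_2(\psi)$ is determined by its values on the generators, and these may be prescribed freely. Let $\mathcal C_d\cong\Z_2^{s+\omega}$ be the module of cocycles with $c(\tau_\fp)=0$ for all $\fp\nmid\fd$. It contains
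\[
c_0=(1-\psi)/2,
\]
and $c_0(\tau_\fp)=1$ for $\fp\mid\fd$.

For $v\in S(\fd)$ define a cocycle $z_v\colon G_v\to\Z_2(\psi)$ as follows. Here \emph{primitive} means integral and non-zero modulo $2$.
\begin{itemize}
\item If $\psi$ is non-trivial on $G_v$, then $z_v$ is the primitive cocycle of the form $2^{-l}(1-\psi)$.
\item If $\psi$ is trivial on $G_v$ and $v$ is finite, then $z_v$ is the primitive cocycle of the form $2^{-l}\log\kappa$.
\item If $\psi$ is trivial on $G_v$ and $v$ is archimedean, then $z_v=0$.
\end{itemize}
Let $u$ be the number of places of the third kind. If $u=0$, then $F$ is totally real.

If $z_v\ne0$, let $i(v)$ be the least $i$ such that $z_v(\sigma_{v,i})$ is odd, and put
\[
R_{v,i}(c)=c(y_{v,i})-\frac{z_v(\sigma_{v,i})}{z_v(\sigma_{v,i(v)})}\,c(y_{v,i(v)})\qquad(i\ne i(v)).
\]
If $z_v=0$, put $R_{v,i}(c)=c(y_{v,i})$ for all $i$. A prime $\fp\mid\fd$ gives the single form
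\begin{equation}\label{Rp}
R_\fp(c)=c(y_\fp)-c(\tau_\fp)\,\frac{1-\psi(y_\fp)}2 .
\end{equation}
The product formula gives $\sum_{v\in S}\dim F_v^\times/F_v^{\times2}=2s$, so the places of $S$ give $2s-(s-u)=s+u$ forms. Together these forms define a linear map
\[
R=R_d\colon\mathcal C_d\longrightarrow\Z_2^{s+u+\omega}.
\]
Suppose that $c\bmod2^k$ is inflated from $G$. Then $R(c)\equiv0\pmod{2^k}$ exactly when $c\circ\iota_v$ is a multiple of $z_v$ modulo $2^k$ for every $v\in S(\fd)$. In particular $R(c_0)=0$. Put
\[
H_k=\{c\in\mathcal C_d/2^k\mathcal C_d:\ R(c)\equiv0\bmod2^k\},\qquad
W=\{b\in\F_2^{s+u+\omega}:\ b\cdot R(\mathcal C_d)\equiv0\bmod 2\}.
\]

\begin{lemma}\label{rank2}
If $\fd$ is exceptional, then $\ker R$ has rank at least $2$.
\end{lemma}

\begin{proof}
Represent a non-zero Selmer class by a cocycle $c$, scaled to take values in $\Z_2$. At a finite place outside $S(\fd)$, the restriction of $c$ is a $\Q_2$-multiple of $1-\psi$ or of $\log\kappa$, so it vanishes on inertia. Thus the homomorphism $(c,\psi)$ to the pro-$2$ group $\Z_2\rtimes\Z_2^\times$ factors through $G$, and $c\in\mathcal C_d$. At each $v\in S(\fd)$ the restriction of $c$ is a multiple of $z_v$, so $R(c)=0$. Since the class is non-zero, $c$ is not a multiple of $c_0$.
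\end{proof}

\begin{lemma}\label{descend}
Let $k\ge0$ and $c\in\mathcal C_d$. If $R(c)\equiv0\pmod{2^k}$, then $c\bmod2^{k+1}$ is inflated from $G$.
\end{lemma}

\begin{proof}
For $k=0$ this holds because $H^1(G,\F_2)=H^1(\cF,\F_2)$. Let $k\ge1$. By induction, $c\bmod2^k$ is inflated from $G$. Its restriction to $G_v$ lifts to $\Z_2(\psi)$ for every $v\in\Sigma$: it is a multiple of $z_v$ if $v\in S(\fd)$, and it is unramified otherwise. So the obstruction in $H^2(G,\F_2)$ to lifting it modulo $2^{k+1}$ is locally trivial on $\Sigma$.

Now $H^2(G,\F_2)$ injects into $H^2(\mathcal O_\Sigma,\mu_2)$. The latter group injects into $\bigoplus_{v\in\Sigma}\mathrm{Br}(F_v)$ because $\Pic(\mathcal O_\Sigma)=0$. Hence a lift exists on $G$. It differs from $c\bmod2^{k+1}$ by $2^k$ times a homomorphism $\cF\to\F_2$, and every such homomorphism factors through $G$.
\end{proof}

We write $U(\fd)$ for the group of $S(\fd)$-units modulo squares, and $b_\fp$ for the coordinate of $b$ belonging to \eqref{Rp}.

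\begin{lemma}\label{dual}
\begin{enumerate}
\item[(a)] Each $a\in H_1$ equals $[x_a]$ for a unique $x_a\in U(\fd)$. For $\fp\mid\fd$ we have $x_a=((-1)^md)^{a(\tau_\fp)}$ in $F_\fp^\times/F_\fp^{\times2}$.
\item[(b)] There is an injective homomorphism $b\mapsto x^b$ from $W$ to $U(\fd)$ such that $x^b=((-1)^{m+1}d)^{b_\fp}$ in $F_\fp^\times/F_\fp^{\times2}$ for $\fp\mid\fd$.
\item[(c)] There is $b_0\in W$, with $(b_0)_\fp=1$ for all $\fp\mid\fd$, such that $b_0\cdot2^{-k}R(c)\equiv0\pmod2$ whenever $R(c)\equiv0\pmod{2^k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\fp\mid\fd$, the cocycle $z_\fp$ is the restriction of $c_0$, and $c_0\equiv[(-1)^md]\pmod2$. This gives (a).

Write Hilbert symbols additively. Modulo $2$, the forms $R_{v,i}$ give a basis of the linear forms on $H^1(G_v,\F_2)=F_v^\times/F_v^{\times2}$ that kill $z_v$. So vectors $b\in\F_2^{s+u+\omega}$ correspond bijectively to families $(x_v)_{v\in S(\fd)}$ of local square classes with $(z_v\bmod2,x_v)_v=0$. Moreover $b\in W$ exactly when this family is orthogonal to $U(\fd)$.

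The map $U(\fd)\to\prod_{v\in S(\fd)}F_v^\times/F_v^{\times2}$ is injective, because $\Pic(\mathcal O_{S(\fd)})=0$. Its image is isotropic by Hilbert reciprocity and has half the dimension. It is therefore its own orthogonal complement, and this defines $x^b$. At $\fp\mid\fd$, the orthogonal complement of $(-1)^md$ is generated by $(-1)^{m+1}d$. This proves (b).

For (c), consider the cocycle $c^*=(1-\kappa\psi^{-1})/2$ with values in $\Z_2(\kappa\psi^{-1})$. Its reduction is $[x_0]$, where $x_0=(-1)^{m+1}d$. Since $2c^*$ is a coboundary and $H^2(F_v,\Z_2(1))$ is torsion free, we have $z_v\cup c^*=0$ for all $v\in S(\fd)$. So $x_0$ is locally orthogonal to every $z_v$. It therefore comes from an element $b_0\in W$, which has $(b_0)_\fp=1$ for $\fp\mid\fd$.

Let $R(c)\equiv0\pmod{2^k}$. By Lemma~\ref{descend}, $c\bmod2^{k+1}$ is a Galois cocycle. For $v\in S(\fd)$ its restriction has the form $\lambda_vz_v+2^ke_v$ with $e_v\in H^1(G_v,\F_2)$, and
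\[
b_0\cdot2^{-k}R(c)\equiv\sum_{v\in S(\fd)}(e_v,x_0)_v\pmod 2.
\]
The class $c\cup c^*\in H^2(F,\mu_{2^{k+1}})$ has invariant $\frac12(e_v,x_0)_v$ at $v\in S(\fd)$, and invariant $0$ elsewhere. The invariants sum to zero, which proves (c).
\end{proof}

\section{Proof of Theorem~\ref{vanish} modulo Theorem~\ref{cancel}}\label{S4}

Fix an integer $k\ge1$. We shall choose a constant $C$, then a constant $B\ge10$, and then let $X\to\infty$. Put $\cL=\log X$ and $Z=\cL^B$. A prime outside $S$ is \emph{small} if its norm is at most $Z$, and \emph{large} otherwise.

Let $\fd_0$ be a product of $\omega_0$ distinct small primes. Let $E/F$ be generated by the square roots of the elements of $U(\fd_0)$. A \emph{cell} for $\fd_0$ is the set of all large primes $\fp$ for which the following data are prescribed:
\begin{itemize}
\item the interval $(P,(1+1/\cL)P]$ containing $\N\fp$, where $P=Z(1+1/\cL)^l\le X$ for an integer $l\ge0$;
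\item the Frobenius element of $\fp$ in $\Gal(E/F)$;
\item the image of $\pi_\fp$ in $\prod_{v\in S}F_v^\times/F_v^{\times2}$.
\end{itemize}
Given distinct cells $\cP_1,\dots,\cP_t$ for $\fd_0$, with left endpoints $P_1,\dots,P_t$, the set of ideals $\fd_0\fp_1\cdots\fp_t$ with $\fp_i\in\cP_i$ is a \emph{box}. Distinct boxes are disjoint. A box is \emph{good} if it contains an ideal of norm at most $X$ and satisfies the following conditions.
\begin{enumerate}
\item[(G1)] $\omega_0\le\frac1{20}\log\cL$ and $t\le2\log\cL$.
\item[(G2)] $\#\cP_i\ge P_i/\cL^5$ for all $i$.
\item[(G3)] $P_i\le Z^C$ for at least $4k$ indices $i$.
\item[(G4)] For every field $F\subset M\subset E$ with $[M:F]\le4$ and every $\sigma\in\Gal(M/F)$, at least $\frac1{10}\log\cL$ of the cells have Frobenius element $\sigma$ in $M$.
\end{enumerate}
For large $X$, condition (G1) implies that all ideals in good boxes have norm at most $2X$.

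\begin{lemma}\label{boxes}
Given $k$ and $\eta>0$, there is $C$ with the following property. For every fixed $B\geq 10$ and all large $X$, at most $\eta X$ squarefree ideals $\fd$ prime to $S$ with $\N\fd\le X$ lie outside the good boxes.
\end{lemma}

\begin{proof}
Let $\fd_0$ be the product of the small primes dividing $\fd$. Summing over $\N\fd\le X$, we have
\[
\sum\omega_0\ll X\log\log Z,\qquad\sum2^{\omega}\ll X\cL,\qquad\sum\log\N\fd_0\ll X\log Z.
\]
So (G1) fails for $o(X)$ ideals, and $\N\fd_0>Z^C$ for $O(X/C)$ ideals. The primes with $Z<\N\fp\le Z^C$ have $\sum1/\N\fp=\log C+o(1)$. If $\log C>10k$, the Tur\'an--Kubilius inequality shows that $O(X/\log C)$ ideals have fewer than $4k$ such prime factors. The implied constants do not depend on $B$. Choose $C$ so that these last two counts total at most $\eta X/2$.

Each interval $(P,(1+1/\cL)P]$ has $\sum1/\N\fp\ll1/\cL$. Hence $O(X(\log\cL)/\cL)$ ideals have two prime factors with norms in the same interval. For $\fd_0$ satisfying (G1) there are $O(\cL^3)$ cells, so the primes in cells that violate (G2) have $\sum1/\N\fp\ll\cL^{-2}$. Since $\sum_{\fd_0}1/\N\fd_0\ll\log Z$, condition (G2) excludes $o(X)$ further ideals.

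For (G4), fix $\fd_0$ with $\N\fd_0\le Z^C$, and fix $M$ and $\sigma$. Put $Y=X/\N\fd_0$, and let $\mathcal Q$ be the set of large primes of norm at most $Y$ with Frobenius element $\sigma$. The conductor of $M/F$ has norm $O(\cL^{BC})$. The Siegel--Walfisz theorem over $F$ \cite{Go}, applied to norms above $\exp(\cL^\theta)$ for arbitrarily small fixed $\theta>0$, gives
\[
\sum_{\fp\in\mathcal Q}\frac1{\N\fp}\ge\Big(\frac14-o(1)\Big)\log\cL .
\]
Let $\omega_{\mathcal Q}$ count prime factors in $\mathcal Q$. The standard upper bound for non-negative multiplicative functions \cite[Theorem 01]{HT} gives
\[
\sum_{\substack{\N\mathfrak n\le Y\\ \mathfrak n\text{ squarefree}}}2^{-\omega_{\mathcal Q}(\mathfrak n)}\ll Y\exp\Big(-\frac12\sum_{\fp\in\mathcal Q}\frac1{\N\fp}\Big)\ll Y\cL^{-1/8+o(1)}.
\]
As $\frac18-\frac{\log2}{10}>\frac1{20}$, only $O(Y\cL^{-1/20})$ of these $\mathfrak n$ have $\omega_{\mathcal Q}(\mathfrak n)<\frac1{10}\log\cL$. There are $O(4^{\omega_0})$ pairs $(M,\sigma)$, and $\sum_{\fd_0}4^{\omega_0}/\N\fd_0\ll(\log Z)^4$. So (G4) also excludes only $o(X)$ ideals.
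\end{proof}

Now fix a good box. The symbol $\E$ will denote expectation over a uniformly chosen $\fd$ in the box and an independent random marking. All terms $o(1)$ below are uniform in the box.

For $v\in S$, the restriction of $\psi_d$ to $G_v$ is constant on the box. So are $u$ and the coefficients of the forms $R_{v,i}$. We identify each $\mathcal C_d$ with $\Z_2^{s+\omega}$ by evaluating at the $\gamma_l$, at the $\tau_\fp$ with $\fp\mid\fd_0$, and at $\tau_{\fp_1},\dots,\tau_{\fp_t}$. For a vector $x$ in the source or the target of $R_d$, let $\bar x\in\F_2^t$ be the reduction of its coordinates at $\fp_1,\dots,\fp_t$. Write $\mathbf1=(1,\dots,1)$, so that $\bar c_0=\bar b_0=\mathbf1$.

Call a pair $(c,w)$ \emph{degenerate} if $(\bar c_i,\bar w_i)$ takes at most two values as $i$ varies. If $\bar c$ is not constant, this means that
\begin{equation}\label{four}
\bar w\in\{0,\ \mathbf1,\ \bar c,\ \bar c+\mathbf1\}.
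\end{equation}
Put $J=\{1,\dots,t\}$ if $u\ge1$, and $J=\{i:\N\fp_i\equiv3\bmod4\}$ if $u=0$. In the second case $-1$ is not a square in $F$. In both cases $\#J\ge\frac1{10}\log\cL$ by (G4). Call $c$ \emph{generic} if $\bar c$ is not constant on $J$. Let $N_j$ be the number of generic elements of $H_j$.

\begin{lemma}\label{few}
For every $\fd$ in the box and every marking, the following hold.
\begin{enumerate}
\item[(a)] The maps $a\mapsto\bar a$ on $H_1$ and $b\mapsto\bar b$ on $W$ are injective.
\item[(b)] If $a\in H_1$ is generic, then $(a,b)$ is degenerate for at most $2^{u+1}$ elements $b\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\bar a=0$. By Lemma~\ref{dual}, $x_a$ lies in $U(\fd_0)$ and is a square at every $\fp_i$. By (G4) it is trivial. The same argument applies to $x^b$ when $\bar b=0$. This proves (a).

If $u\ge1$, then (b) follows from (a) and \eqref{four}. Let $u=0$. Since $b_0\in W$, it is enough to exclude $\bar b=\bar a$. In that case $x=x_ax^b$ lies in $U(\fd_0)$, and its square class at $\fp_i$ is $(-1)^{\bar a_i}$. Thus $x$ is a square at every $\fp_i$ with $i\notin J$. Condition (G4) for $F(\sqrt{-1},\sqrt x)$ forces $x=\pm1$. Then $\bar a$ is constant on $J$, a contradiction.
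\end{proof}

Write $e(x)=\exp(2\pi ix)$, viewed as a character of $\Q_2/\Z_2$. The next result is proved in Section~\ref{S5}.

\begin{theorem}\label{cancel}
Given $k$, $C$ and $A>0$, there is $B$ such that the following holds for all large $X$ and every good box. Let $0\le j<k$, and let $(c,w)\in\Z_2^{s+\omega}\times\Z_2^{s+u+\omega}$ be non-degenerate. Suppose that $(\bar c_i,\bar w_i)=(0,0)$ for at least $j$ indices $i$ with $P_i\le Z^C$. Then
\[
\Big|\E\ e\Big(\frac{w\cdot R_d(c)}{2^{j+1}}\Big)\Big|\le\cL^{-A}.
\]
\end{theorem}

We take $A=3k+4$. By (G1) there are $O(\cL^{3k+3})$ pairs consisting of $c\bmod2^k$ and $b\in\F_2^{s+u+\omega}$. So an error $\cL^{-A}$ for each pair gives a total error $o(1)$.

\begin{lemma}\label{first}
We have $\E N_1\le4+o(1)$. With probability $1-o(1)$, every element of $H_1$ other than $0$ and $c_0$ is generic.
\end{lemma}

\begin{proof}
Let $\mathcal A\subset\F_2^{s+\omega}$ be a set of vectors $a$ with $\bar a$ non-constant. Then
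\[
\#(H_1\cap\mathcal A)=2^{-(s+u+\omega)}\sum_{a\in\mathcal A}\sum_b(-1)^{b\cdot R(a)}.
\]
By Theorem~\ref{cancel} with $j=0$, the non-degenerate pairs contribute $o(1)$ to the expectation. Let $R^0$ consist of the $s+u+\omega_0$ components of $R$ at $S(\fd_0)$. In the degenerate terms, fix $a$ and one of the four values \eqref{four} of $\bar b$, and sum over the other coordinates of $b$. This shows that these terms contribute at most
\begin{equation}\label{degbound}
4\cdot2^{-t}\,\#\{a\in\mathcal A:\ R^0(a)\equiv0\bmod2\}.
\end{equation}
A linear relation modulo $2$ among the components of $R^0$ is an element $b\in W$ with $\bar b=0$. By Lemma~\ref{few}(a), $R^0$ is therefore surjective modulo $2$. So \eqref{degbound} is at most $4\cdot2^{-u}$, which proves the first assertion.

Next let $\mathcal A$ consist of the non-generic $a$ with $\bar a$ non-constant. Then $\#\mathcal A\le2^{s+\omega_0+t-\#J+1}$, so \eqref{degbound} is at most $2^{s+\omega_0+3-\#J}=o(1)$. By Lemma~\ref{few}(a), the only elements of $H_1$ with $\bar a$ constant are $0$ and $c_0$.
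\end{proof}

\begin{lemma}\label{step}
For $1\le j<k$ we have $\E N_{j+1}\le2\,\E N_j+o(1)$.
\end{lemma}

\begin{proof}
For $c\bmod2^{j+1}$ and $b\in\F_2^{s+u+\omega}$, put $T(c,b)=(-1)^{b\cdot2^{-j}R(c)}$ if $R(c)\equiv0\pmod{2^j}$, and $T(c,b)=0$ otherwise. Then
\begin{equation}\label{Nj}
N_{j+1}=2^{-(s+u+\omega)}\sum_{c\text{ generic}}\ \sum_bT(c,b).
\end{equation}

Since $j\ge1$, adding $2^ja$ to $c$ does not change $\bar c$. The sum of $T(c+2^ja,b)$ over $a\in\F_2^{s+\omega}$ vanishes unless $b\in W$ and $c\bmod2^j$ lies in $H_j$. In that case it has absolute value $2^{s+\omega}$. By Lemma~\ref{few}(b), the degenerate pairs therefore contribute at most $2^{-u}\cdot2^{u+1}N_j=2N_j$ to \eqref{Nj}.

We group the other terms by the value of $(\bar c,\bar b)$. By $R(c_0)=0$ and Lemma~\ref{dual}(c),
\[
T(c+c_0,b)=T(c,b)=T(c,b+b_0).
\]
So the sum over a group is unchanged if we add $\mathbf1$ to $\bar c$ or to $\bar b$. By (G3), some value of $(\bar c_i,\bar b_i)$ occurs for at least $k$ indices with $P_i\le Z^C$. We may thus assume that this value is $(0,0)$. Finally, $T(c,b)$ is the average of $e(w\cdot R(c)/2^{j+1})$ over the $w\bmod2^{j+1}$ with $w\equiv b\pmod2$. Theorem~\ref{cancel} gives $|\E\,T(c,b)|\le\cL^{-A}$, so the non-degenerate pairs contribute $o(1)$ to the expectation of \eqref{Nj}.
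\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanish}, modulo Theorem~\ref{cancel}]
Given $k$ and $\eta$, choose $C$ by Lemma~\ref{boxes} and then $B$ by Theorem~\ref{cancel}. On each good box, Lemmas~\ref{first} and~\ref{step} give
\[
\E N_k\le2^{k+1}+o(1).
\]

Suppose $\fd$ is exceptional. The module $\ker R$ is saturated in $\mathcal C_d$, and has rank at least $2$ by Lemma~\ref{rank2}. So it contains an element $c_1$ that is independent of $c_0$ modulo $2$. The combinations $\lambda c_0+\lambda'c_1$ with $\lambda'$ odd give $4^k/2$ distinct elements of $H_k$, none of which reduces to $0$ or $c_0$ modulo $2$. Outside the event of probability $o(1)$ in Lemma~\ref{first}, all of them are generic.

By Markov's inequality, the proportion of exceptional ideals in the box is at most $2^{2-k}+o(1)$. The good boxes are disjoint and consist of ideals of norm at most $2X$. Hence the number of exceptional $\fd$ with $\N\fd\le X$ is at most
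\[
\big(O(2^{-k})+\eta+o(1)\big)X,
\]
with an implied constant independent of $k$ and $\eta$. As $k$ and $\eta$ are arbitrary, this number is $o(X)$.
\end{proof}

\section{Proof of Theorem~\ref{cancel}}\label{S5}

We begin with a large sieve inequality of a standard type.

\begin{lemma}\label{sieve}
For each $N$ there is $\lambda>0$ with the following property. Let $M$ be a number field of degree at most $N$, and let $P,Q\ge2$. Let $\Xi$ be a set of at most $Q$ primitive quadratic Hecke characters $\theta$ of $M$, each satisfying $|\mathrm{disc}\,M|\cdot\N(\mathrm{cond}\,\theta)\le Q$. Let $\cP$ be a set of primes of $M$ of norm at most $2P$. If $\nu$ is a positive integer with $P^\nu\ge Q^\lambda$, then
\[
\sum_{\theta\in\Xi}\Big|\sum_{\mathfrak P\in\cP}\theta(\mathfrak P)\Big|^{2\nu}\ll_N(2\nu P\,\#\cP)^\nu\,(\nu\log2P)^N.
\]
\end{lemma}

\begin{proof}
Put $Y=(2P)^\nu$. The $\nu$-th power of the inner sum is $\sum_{\N\mathfrak n\le Y}a_{\mathfrak n}\theta(\mathfrak n)$, where $\sum a_{\mathfrak n}^2\le\nu!\,(\#\cP)^\nu$. By duality, the left side is at most
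\[
\nu!\,(\#\cP)^\nu\max_{\theta\in\Xi}\sum_{\theta'\in\Xi}\Big|\sum_{\N\mathfrak n\le Y}\theta(\mathfrak n)\theta'(\mathfrak n)\Big|.
\]
The term $\theta'=\theta$ is $O_N(Y(\log Y)^N)$. For $\theta'\ne\theta$, the convexity bound for Hecke $L$-functions \cite{Ra} and Perron's formula give $O_N(Q^{\lambda_0}Y^{1-\eta_0})$, with $\lambda_0,\eta_0>0$ depending only on $N$. Take $\lambda=(\lambda_0+1)/\eta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cancel}]
Write $a=\bar c$ and $b=\bar w$. Implied constants may now depend on $k$ and $C$.

\medskip
\noindent\textbf{Step 1. Choice of directions.}
Let $I_0$ be a set of $j$ indices with $P_i\le Z^C$ and $(a_i,b_i)=(0,0)$. The pair $(a_i,b_i)$ takes at least three values, so we can choose distinct indices $r,q\notin I_0$ as follows.
\begin{itemize}
\item If $j=0$, then $a_r\ne a_q$ and $b_r\ne b_q$.
\item If $j\ge1$, then $a_r=b_q=1$ and $a_qb_r=0$.
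\end{itemize}
Indeed, among any three elements of $\F_2^2$, two differ in both coordinates. Also, any two distinct non-zero elements can be labelled as in the second case.

Put $I=I_0\cup\{r,q\}$ and $\Phi=w\cdot R_d(c)$. For each $i\in I$ take two independent primes $\fp_i,\fp_i'\in\cP_i$. Let $\Delta\Phi$ be the alternating sum of $\Phi$ over the $2^{j+2}$ ways of choosing one prime from each pair, with the marking and the other primes held fixed. Applying the Cauchy--Schwarz inequality once for each $i\in I$, as in \cite{BNS}, we obtain
\begin{equation}\label{box}
\big|\E\,e(\Phi/2^{j+1})\big|^{2^{j+2}}\le\E\,e(\Delta\Phi/2^{j+1}).
\end{equation}
By (G2), the terms in which $\fp_i=\fp_i'$ for some $i$ contribute $O(\cL^5/Z)$. We discard them. Write $\fr,\fr',\fq,\fq'$ for $\fp_r,\fp_r',\fp_q,\fp_q'$. Put
\[
\alpha_i=[\pi_{\fp_i}\pi_{\fp_i'}]\quad(i\in I),\qquad\alpha=\prod_{i\in I_0}\alpha_i .
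\]
The product is the pointwise product of $\F_2$-valued functions, so $\alpha=1$ if $j=0$.

\medskip
\noindent\textbf{Step 2. The difference $\Delta\Phi$.}
For a generator $x$ of $\cF$ and $y\in\cF$, view the Fox derivative $\partial y/\partial x\in\Z_2[[\cF]]$ as a $\Z_2$-valued measure $\mu_{x,y}$ on $\cF$ (see \cite{Mo}). It does not depend on $d$, and
\[
c(y)=\sum_xc(x)\int\psi_d\,d\mu_{x,y}.
\]
For $I'\subset I$, the iterated difference of $\psi_d$ in the directions of $I'$ is
\begin{equation}\label{diff}
\equiv2^{\#I'}\prod_{i\in I'}\alpha_i\pmod{2^{\#I'+1}},
\end{equation}
whatever the other primes are. This is because $\chi_{\pi_{\fp_i}}-\chi_{\pi_{\fp_i'}}\equiv2\alpha_i\pmod4$.

The function $\Phi$ is a linear combination of two kinds of terms, with coefficients in $\Z_2$ that are constant on the box.

The first kind is $\int\psi_d\,d\mu_{x,y}$. Suppose that $x$ and $y$ together depend on at most one index in $I$. Then \eqref{diff}, applied in $j+1$ other directions, shows that the term contributes $0$ modulo $2^{j+1}$. Otherwise $x=\tau_{\fp_i}$ and $y=y_{\fp_l}$ for distinct $i,l\in I$, and the coefficient is $\equiv a_ib_l\pmod2$. The other $j$ directions give a factor $2^j$. So the term matters only if $a_ib_l=1$, which forces $\{i,l\}=\{r,q\}$.

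The second kind is $(1-\psi_d(y_\fp))/2$, from \eqref{Rp}. If $\fp$ is not one of the varying primes, then \eqref{diff} with $I'=I$ shows that the contribution is $0$ modulo $2^{j+1}$. If $\fp=\fp_i$ with $i\in I$, the coefficient is $\equiv a_ib_i\pmod2$, and the other $j+1$ directions give $2^j\prod_{l\ne i}\alpha_l(y_{\fp_i})$ modulo $2^{j+1}$.

For $i\in\{r,q\}$ put
\[
\Theta_i(y)=\int\alpha\,d\big(\mu_{\tau_{\fp_i},y}+\mu_{\tau_{\fp_i'},y}\big)\in\F_2 .
\]
We have shown that $2^j$ divides $\Delta\Phi$, and that modulo $2$
\begin{equation}\label{top}
\begin{split}
2^{-j}\Delta\Phi\equiv{}&a_rb_q\big(\Theta_r(y_\fq)+\Theta_r(y_{\fq'})\big)+a_qb_r\big(\Theta_q(y_\fr)+\Theta_q(y_{\fr'})\big)\\
&+a_qb_q\big((\alpha\alpha_r)(y_\fq)+(\alpha\alpha_r)(y_{\fq'})\big)+a_rb_r\big((\alpha\alpha_q)(y_\fr)+(\alpha\alpha_q)(y_{\fr'})\big).
\end{split}
\end{equation}
Since $\pi_\fq\pi_{\fq'}$ is a square at every place of $S$, quadratic reciprocity gives
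\begin{equation}\label{rec}
\alpha_q(y_\fr)=[\pi_\fr](y_\fq)+[\pi_\fr](y_{\fq'}),
\end{equation}
and likewise for $\fr'$.

If $j=0$, then $\Theta_i=\alpha_i$. By \eqref{rec} the four brackets in \eqref{top} are equal, and their coefficients sum to $(a_r+a_q)(b_r+b_q)=1$. If $j\ge1$, the second term of \eqref{top} is absent, and we apply \eqref{rec} to the fourth. In both cases we find
\begin{equation}\label{phi}
e(\Delta\Phi/2^{j+1})=(-1)^{\varphi(y_\fq)+\varphi(y_{\fq'})},\qquad\varphi=\Theta_r+\beta.
\end{equation}
Here $\beta=0$ if $j=0$, while for $j\ge1$
\[
\beta=a_q\,\alpha\alpha_r+b_r\big(\alpha(y_\fr)[\pi_\fr]+\alpha(y_{\fr'})[\pi_{\fr'}]\big).
\]
The function $\varphi$ on $\cF$ depends neither on $\fq,\fq'$ nor on the marking. The function $\beta$ factors through the abelianization of $G$.

\medskip
\noindent\textbf{Step 3. The average over markings.}
Let $M=F(\sqrt{\pi_{\fp_i}\pi_{\fp_i'}}:i\in I_0)$. Put $\Gamma=\Gal(M/F)\cong\F_2^j$ and $\Lambda=\F_2[\Gamma]$. On $\Gamma$, the function $\alpha$ is the indicator of a single element $g^*$. Let $D\colon\cF\to\Lambda$ be the cocycle that takes the value $1$ at $\tau_\fr$ and $\tau_{\fr'}$, and the value $0$ at the other generators. Then $\Theta_r(y)$ is the coefficient of $g^*$ in $D(y)$.

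Let $\mathcal R$ be the kernel of $\cF\to G$. It acts trivially on $\Lambda$. So $D(\rho y)=D(\rho)+D(y)$ for $\rho\in\mathcal R$, and $D(\mathcal R)$ is a $\Gamma$-stable subgroup of $\Lambda$. If $D(\mathcal R)\neq0$, it follows that $\Theta_r$ restricts to a non-zero homomorphism on $\mathcal R$. In that case \eqref{phi} averages to zero over the lift $y_\fq$.

It remains to treat the case where $D$ is inflated from $G$. This happens exactly when $G$ carries a cocycle with the prescribed values at the images of the generators. For $\fp\in\cP_q$, the prescribed value says that $\iota_\fp(\sigma_{\fp,1})$ lies in the kernel of the associated homomorphism $G\to\Lambda\rtimes\Gamma$, and this kernel is normal. Hence neither the existence of the cocycle on $G$ nor the cocycle itself depends on the maps $\iota_\fp$ with $\fp\in\cP_q$.

Fix all the other maps $\iota_v$, and average \eqref{phi} over $\iota_\fq$ and $\iota_{\fq'}$. The result is $f(\fq)f(\fq')$, where $f(\fq)$ is the mean of $(-1)^\varphi$ over the conjugates in $G$ of $\sigma=\iota_\fq(\sigma_{\fq,2})$.

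We compute $f$. Let $H$ be the kernel of $G\to\Gamma$. The homomorphism $D\colon H\to\Lambda$ is surjective, since its image is $\Gamma$-stable and contains $D(\tau_\fr)=1$. Let $g$ be the image of $\sigma$ in $\Gamma$. For $h\in H$ we have
\[
D(h\sigma h^{-1})=D(\sigma)+(1+g)D(h).
\]
If $g\ne1$, the coefficient of $g^*$ in $(1+g)D(h)$ is a non-zero homomorphism in $h$. Since $\beta$ is a class function, $f(\fq)=0$.

The restriction of $\varphi$ to $H$ is a homomorphism, because $\alpha$ vanishes on $H$ when $j\ge1$. So $(-1)^\varphi$ defines a quadratic Hecke character $\theta_\fr$ of $M$. It is unramified outside the places above $S$, above $\fr$ and $\fr'$, and above the $\fp_i,\fp_i'$ with $i\in I_0$. We have
\begin{equation}\label{f}
f(\fq)=\begin{cases}2^{-j}\sum_{\mathfrak Q\mid\fq}\theta_\fr(\mathfrak Q)&\text{if $\fq$ splits completely in $M$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
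For $y\in\cF$ we have $\varphi(y\tau_\fr y^{-1})=\alpha(y)+\beta(\tau_\fr)$. This equals $1$ if $j=0$, and takes both values if $j\ge1$. So $\theta_\fr$ ramifies at some prime above $\fr$. In particular, when $\fr$ varies and the other data are fixed, the characters $\theta_\fr$ are distinct.

\medskip
\noindent\textbf{Step 4. The average over $\fr$, $\fq$ and $\fq'$.}
Fix $\fr'$, the primes indexed by $I_0$, and the maps $\iota_v$ for $v\notin\cP_q$. Let $\Xi$ be the set of characters $\theta_\fr$, for those $\fr\ne\fr'$ such that $D$ is inflated from $G$. Let $\cP$ be the set of primes of $M$ above the primes of $\cP_q$ that split completely, so that $\#\cP\le2^j\#\cP_q$. By \eqref{f}, the conditional expectation of \eqref{phi} is at most $\Omega+O(\cL^5/Z)$, where
\[
\Omega=\frac1{\#\cP_r}\sum_{\theta\in\Xi}\Big|\frac1{2^j\#\cP_q}\sum_{\mathfrak Q\in\cP}\theta(\mathfrak Q)\Big|^2 .
\]

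The degree of $M$ is at most $N=2^k[F:\Q]$. The primes indexed by $I_0$ have norm at most $2Z^C$, and $Z\le P_r$. So Lemma~\ref{sieve} applies with $P=P_q$ and $Q=P_r^{\lambda_1}$, where $\lambda_1$ is independent of $B$. Put $\lambda_2=\lambda\lambda_1$ and
\[
\nu=\lceil\lambda_2\log P_r/\log P_q\rceil\ll\cL .
\]
H\"older's inequality, Lemma~\ref{sieve} and (G2) give
\[
\Omega\ll(\#\cP_r)^{-1/\nu}\,\frac{\nu P_q}{\#\cP_q}\,(\nu\log2P_q)^N\ll(\#\cP_r)^{-1/\nu}\cL^{2N+6}.
\]
Since $B\ge10$, condition (G2) also gives $\#\cP_r\ge P_r^{1/2}$. Therefore
\[
\frac{\log\#\cP_r}\nu\ge\frac12\Big(\frac1{\log P_r}+\frac{\lambda_2}{\log P_q}\Big)^{-1}\ge\frac{\log Z}{2+2\lambda_2}.
\]
The right side of \eqref{box} is thus
\[
\ll\cL^{\,2N+6-B/(2+2\lambda_2)}+\cL^{\,5-B}.
\]
The numbers $N$ and $\lambda_2$ do not depend on $B$. For $B$ large enough, and then $X$ large, the right side of \eqref{box} is therefore at most $\cL^{-2^{k+1}A}$. This proves Theorem~\ref{cancel}, and with it Theorems~\ref{vanish} and~\ref{main}.
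\end{proof}

\end{document}
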